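\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{Long cycles in subgraphs of hypercubes and Hamming graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an Erd\H{o}s--Gallai theorem for the hypercube. If $d$ is a
sufficiently large integer, then every subgraph of a hypercube with $N$
vertices and more than $d(N-1)/2$ edges has a cycle of length at least
$2^d$. Both the number of edges and the length are best possible. In
particular, average degree $d$ forces a path of length $2^d-1$, which
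confirms a conjecture of Long for all large $d$. The theorem extends to
the Hamming graphs $K_q^n$, with $q^{d/(q-1)}$ in place of $2^d$.
\end{abstract}

\section{Introduction}

How many edges force a long cycle? Erd\H{o}s and Gallai~\cite{EG} showed
that for $d\ge2$, a graph with $N$ vertices and more than $d(N-1)/2$
edges has a cycle of length at least $d+1$. The extremal examples are
built from cliques. One therefore expects much longer cycles if the
graph is required to lie in a host graph that has no small dense pieces.

For random and pseudorandom hosts this has been studied under the name of
global resilience. Dellamonica, Kohayakawa, Marciniszyn and
Steger~\cite{DKMS} and Krivelevich, Kronenberg and Mond~\cite{KKM} treated
undirected graphs. Ben-Eliezer, Krivelevich and Sudakov~\cite{BKS} treated
directed graphs. Their method is to locate dense pieces by the sparse
regularity lemma, cover each piece almost entirely by a path found with
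depth first search (DFS), and paste the paths together.

Here the host is the hypercube $Q_n$. Long~\cite{Long} proved that a
subgraph of $Q_n$ of \emph{minimum} degree at least $d\ge2$ has a path of
length $2^d-1$, and in fact a cycle of length at least $2^d$. A
$d$-dimensional subcube shows that this is tight. If only the
\emph{average} degree is $d$, then passing to a subgraph of minimum degree
$d/2$ gives a path of length about $2^{d/2}$. Long conjectured that
average degree $d$ already forces length $2^d-1$. He also proposed the
bound $3^{d/2}-1$ for subgraphs of minimum degree $d$ of the torus
$C_3^n$.

Leader and Long~\cite{LL} solved the corresponding average degree problem
for geodesics. For paths and cycles, Krivelevich's DFS argument for
locally sparse graphs~\cite{Kri}, combined with the edge isoperimetric
inequality, gives length $\Omega(2^d/d)$. We know of no better bound.
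In this paper we prove both of Long's conjectures for all sufficiently
large $d$, in a stronger form.

\subsection{The host graphs}

Fix an integer $q\ge2$. The \emph{Hamming graph} $K_q^n$ has vertex set
$[q]^n$, and two vertices are adjacent if they differ in exactly one
coordinate, the \emph{direction} of the edge. Thus $K_2^n=Q_n$ and
$K_3^n=C_3^n$. A \emph{subcube} of dimension $k$ is a set obtained by
fixing all but $k$ coordinates, and a \emph{full subcube} is the subgraph
of $K_q^n$ induced by a subcube. It is $(q-1)k$-regular and
edge-transitive, and it is Hamiltonian if it has at least three vertices.

All logarithms are to base $q$. For a nonempty subgraph $G$ of $K_q^n$,
not necessarily induced, with $|G|$ vertices and $e(G)$ edges, put
\[
 \rho(G)=\frac{2e(G)}{(q-1)|G|},\qquad \df(G)=\log|G|-\rho(G).
\]
We call these the \emph{density} and the \emph{defect} of $G$. A full
subcube of dimension $k$ has density $k$ and defect $0$. The edge
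isoperimetric inequality (see~\cite{Harper,Lindsey}) says that the defect
is never negative.

\subsection{Our results}

Our main theorem is the following. The threshold $d_0$ does not depend on
$n$.

\begin{thm}\label{thm:main}
For every $q\ge2$ there is $d_0$ such that the following holds for all
integers $d\ge d_0$ and all $n$. Every subgraph $G$ of $K_q^n$ with more
than $d(|G|-1)/2$ edges has a cycle of length at least $q^{d/(q-1)}$.
\end{thm}

The cases $q=2$ and $q=3$ of the next corollary contain the two
conjectures for $d\ge d_0$.

\begin{cor}\label{cor:path}
Let $d\ge d_0$ be an integer and let $k=d/(q-1)$. Every subgraph $G$ of
$K_q^n$ of average degree at least $d$ has a path with at least $q^k$
vertices. If $G$ has no path with more than $q^k$ vertices, then $k$ is an
integer and every component of $G$ is a full subcube of dimension $k$.
\end{cor}

In the language of resilience, for $d_0\le d\le n$ the least number of
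edges whose removal from $Q_n$ destroys all paths with more than $2^d$
vertices is exactly $(n-d)2^{n-1}$.

For real $d$ we obtain an approximate answer. Let $m_q(d)$ be the least
order of a subgraph of $K_q^n$, over all $n$, that has average degree at
least $d$. Then
$q^{d/(q-1)}\le m_q(d)\le q^{\lceil d/(q-1)\rceil}$, and clearly average
degree $d$ cannot force a cycle longer than $m_q(d)$.

\begin{thm}\label{thm:asym}
For every $q\ge2$ and $\eps>0$ there is $d_1$ such that for all real
$d\ge d_1$ and all $n$, every subgraph of $K_q^n$ of average degree at
least $d$ has a cycle of length at least $(1-\eps)\,m_q(d-\eps)$.
\end{thm}

Finally, Theorem~\ref{thm:main} is sharp in both parameters.

\begin{prop}\label{prop:sharp}
Let $d=(q-1)k$, where $k\ge2$ is an integer. There is a subgraph of a
Hamming graph $K_q^n$ with more than $d(|G|-1)/2$ edges and no cycle longer
than $q^k$, where $|G|$ is its order. There are also arbitrarily large
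subgraphs $G$ of such Hamming graphs with exactly $d(|G|-1)/2$ edges and no
cycle of length at least $q^k$.
\end{prop}

\paragraph{Our tools.}
The starting point is the observation on which~\cite{BKS} rests: during
DFS, the path held in the stack separates the explored vertices from the
unvisited ones. We use it, in the form for cycles given in~\cite{Kri}, to
show that a subgraph with no long cycle has a \emph{small} subgraph of
almost the same density. Such a subgraph is nearly extremal for the
isoperimetric inequality.

The main new step, Lemma~\ref{lem:cover}, shows that a nearly extremal
graph is almost covered by a few long cycles. It plays the part that
regular pairs play in~\cite{BKS}. Its proof uses an entropy inequality of
Han's type~\cite{Han} to tile the graph with small full subcubes. Joining
small subcubes along a tree is an idea also used by Condon, Espuny
D\'{\i}az, Gir\~ao, K\"uhn and Osthus~\cite{CEGKO} for random subgraphs of
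$Q_n$. We then paste the long cycles together, using connectivity obtained
by a variant of Mader's argument~\cite{Mader}.

\medskip

Section~\ref{sec:tools} develops these tools. Section~\ref{sec:proof}
proves the two theorems and the corollary, and Section~\ref{sec:sharp}
proves Proposition~\ref{prop:sharp}. Throughout, $q$ is fixed, all graphs
are subgraphs of $K_q^n$ unless stated otherwise, and constants may depend
on $q$ but never on $n$. Disjoint means vertex-disjoint.

\section{Isoperimetry, depth first search and long cycles}\label{sec:tools}

\subsection{Two isoperimetric lemmas}

We need the isoperimetric inequality together with a stability statement.
For $q=2$ a sharper stability theorem is due to Ellis~\cite{Ellis}; see
also~\cite{KL,KeL}. We give a proof that covers every $q$.

\begin{lem}\label{lem:iso}
Every $G$ satisfies $\df(G)\ge0$. There is $c=c(q)>0$ such that if
$\df(G)\le c$, then some subcube $Q$ satisfies
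\[
 |V(G)\triangle Q|\le 4q\,\df(G)\,|G|.
\]
In particular, $\df(G)=0$ only if $G$ is a full subcube.
\end{lem}

\begin{proof}
For a probability vector $p=(p_1,\dots,p_q)$ let
$h(p)=-\sum_a p_a\log p_a$ and
\[
 g(p)=\frac2{q-1}\sum_{a<b}\min(p_a,p_b)
     =1-\frac1{q-1}\sum_{a<b}|p_a-p_b|.
\]
On the simplex $p_1\ge\dots\ge p_q$, the function $g$ is linear and $h$ is
strictly concave. The vertices of this simplex are the uniform
distributions on $[j]$, $1\le j\le q$, where $g=(j-1)/(q-1)$ and
$h=\log j$. Hence $h\ge g$, with equality only at the point masses and at
the uniform distribution on $[q]$. Near the latter, $1-h$ is of second
order in the distance, while $1-g$ is of first order. By compactness we can
choose $0<c\le1/(4q)$ so that $h(p)-g(p)\le c$ implies one of the following.
\begin{enumerate}
\item[(i)] Some $p_a$ is at least $1-q^{-3}$.
\item[(ii)] All $p_a$ are positive, and $1-h(p)\le(1-g(p))/2$.
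\end{enumerate}

We use induction on $n$, the case $n=0$ being trivial. Let $G_a$ be the
subgraph of $G$ induced by the vertices with last coordinate $a$, and let
$p_a=|G_a|/|G|$. Write the number of edges of $G$ in direction $n$ as
$\sigma(q-1)|G|/2$. The edges between $G_a$ and $G_b$ form a matching, so
$\sigma\le g(p)$. Thus $\tau:=h(p)-\sigma\ge h(p)-g(p)\ge0$, and
\begin{equation}\label{eq:split}
 \df(G)=\tau+\sum_{a:\,p_a>0}p_a\df(G_a).
\end{equation}
This proves that $\df(G)\ge0$. Now let $D=\df(G)\le c$. Then $\tau\le c$,
so (i) or (ii) holds.

In case (i) put $y=1-p_a$. We have $g(p)\le2y$ and
$h(p)\ge y\log(1/y)\ge3y$, so $\tau\ge y$. By~\eqref{eq:split},
$(1-y)\df(G_a)\le D-y$, and in particular $\df(G_a)\le D$. The subcube $Q$
given by induction for $G_a$ satisfies
\[
 |V(G)\triangle Q|\le4q(D-y)|G|+y|G|\le4qD|G|.
\]

In case (ii) we have $1-h(p)\le(1-\sigma)/2$, so $1-\sigma\le2\tau$. Let
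$S_a\subseteq[q]^{n-1}$ be the projection of $V(G_a)$. There are at most
$\sum_{a<b}|S_a\cap S_b|$ edges in direction $n$, whence
\[
 \sum_{a<b}|S_a\triangle S_b|\le(q-1)(1-\sigma)|G|\le2q\tau|G|.
\]
By~\eqref{eq:split}, some $a$ has $\df(G_a)\le D-\tau$. Let
$Q'\subseteq[q]^{n-1}$ be the subcube given by induction for $G_a$, and let
$Q=Q'\times[q]$. The last display gives $q|S_a|\le(1+2q\tau)|G|$, and
\[
 |V(G)\triangle Q|\le q|S_a\triangle Q'|+2q\tau|G|
 \le\big(4q(D-\tau)(1+2q\tau)+2q\tau\big)|G|\le4qD|G|,
\]
where the last step uses $2qD\le1/2$.

Finally, if $\df(G)=0$, then $V(G)$ is a subcube, and the value of
$\rho(G)$ shows that $G$ contains all of its edges.
\end{proof}

The second lemma says that a small set cannot carry much of the density.

\begin{lem}\label{lem:small}
For every $\beta>0$ there is $0<\eta\le1/2$ such that, in every $G$ with
$N$ vertices, every set $A$ of at most $\eta N$ vertices meets at most
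$\beta N\log N$ edges.
\end{lem}

\begin{proof}
We may assume that $A\neq\emptyset$, so that $N\ge1/\eta$. By
Lemma~\ref{lem:iso}, $A$ spans at most $q\eta N\log N$ edges. Suppose that
$e>0$ edges join $A$ to its complement, and put $a=e/(2|A|)$ and
$b=e/(2N)$. Then $a\ge b/\eta$. In the bipartite graph formed by these
edges, repeatedly delete a vertex of $A$ of degree less than $a$, or a
vertex outside $A$ of degree less than $b$. Fewer than $e$ edges are
deleted, so a nonempty graph $J$ remains.

Fix $v\in A\cap V(J)$. Let $Z_0=\{v\}$, and let $Z_{i+1}$ consist of the
$J$-neighbors of $Z_i$ that are at Hamming distance $i+1$ from $v$. A
vertex of $Z_i$ has at most $i(q-1)$ neighbors at distance at most $i$ from
$v$, and a vertex of $Z_{i+1}$ has at most $i+1$ neighbors in $Z_i$. Put
$\ell=\lfloor b/(4q)\rfloor$. For $i<2\ell$ both $i(q-1)$ and $i+1$ are at
most $b/2$. Hence $|Z_{i+1}|\ge(a/b)|Z_i|$ for even $i<2\ell$, and
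$|Z_{i+1}|\ge|Z_i|$ for odd $i<2\ell$. It follows that
$N\ge\eta^{-\ell}$, and so
\[
 e=2Nb\le8qN(\ell+1)\le\frac{16qN\log N}{\log(1/\eta)}.
\]
A sufficiently small $\eta$ therefore has the required property.
\end{proof}

\subsection{Nearly extremal graphs are almost covered by long cycles}

\begin{lem}\label{lem:cover}
For every $0<\eps<1$ there are $\delta>0$ and $N_0$ such that the following
holds. If $H$ has $N\ge N_0$ vertices and $\rho(H)\ge(1-\delta)\log N$,
then $H$ contains disjoint cycles, each of length at least $N^{1-\eps}$,
that together cover at least $(1-\eps)N$ vertices.
\end{lem}

\begin{proof}
Let $\beta=\eps^2/(8q^2)$, and take $\eta$ from Lemma~\ref{lem:small}. Put
$M=q/\eta$, $b=\lceil2/\eta\rceil$ and $\theta=(\beta/(M+1))^2$. Choose, in
this order, positive integers $j_0,j,s$ with
\[
 q^{j_0}\ge b,\qquad j\ge\max\{2j_0/\beta,\,4/\beta^2\},\qquad
 \log s\ge4j/\theta.
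\]
The defect depends only on the numbers of vertices and edges. So there is
$\gamma>0$ such that every graph with at most $s$ vertices and positive
defect has defect at least $\gamma$. Let
$\delta=\min\{\eps^2/2,\theta\gamma/(4j)\}$. Finally, put $\lambda=\log N$
and $m=\lfloor\lambda/j\rfloor$, and take $N_0$ so large that
$m\ge\lambda/(2j)$.

\medskip\noindent\emph{Step 1: most fibers are full subcubes.}
For $B\subseteq[n]$ and $v\in V(H)$, the \emph{$B$-fiber} $F_B(v)$ is the
subgraph of $H$ induced by the vertices that agree with $v$ outside $B$.
Let $X$ be a uniformly random vertex of $H$, and let $\mathbf H$ denote
entropy to base $q$. For any partition $B_1,\dots,B_m$ of $[n]$,
\[
 \sum_{t=1}^m\E\log|F_{B_t}(X)|
 =\sum_{t=1}^m\mathbf H\big(X_{B_t}\mid X_{[n]\setminus B_t}\big)
 \le\sum_{t=1}^m\mathbf H\big(X_{B_t}\mid X_{B_1\cup\dots\cup B_{t-1}}\big)
 =\lambda.
\]
Also $\sum_t\E\rho(F_{B_t}(X))=\rho(H)$, since each edge lies in a
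$B_t$-fiber for exactly one $t$. Now assign the coordinates to the $m$
parts independently and uniformly, and let $B=B_1$. By symmetry,
\[
 \E\log|F_B(X)|\le\frac\lambda m\le2j,\qquad
 \E\df(F_B(X))\le\frac{\df(H)}m\le2j\delta.
\]
Both random variables are nonnegative. By Lemma~\ref{lem:iso}, a fiber that
is not a full subcube has more than $s$ vertices or has defect at least
$\gamma$. Writing $\theta_v$ for the probability that $F_B(v)$ is not a full
subcube, we get from Markov's inequality that
\begin{equation}\label{eq:theta}
 \frac1N\sum_v\theta_v\le\frac{2j}{\log s}+\frac{2j\delta}\gamma\le\theta.
\end{equation}

\medskip\noindent\emph{Step 2: most edges respect a tiling.}
Let $D(v)$ be the set of directions of the edges of $H$ at $v$. By
Lemma~\ref{lem:iso}, $\sum_v|D(v)|\le qN\lambda$. Call $v$ \emph{typical}
if $\beta\lambda\le|D(v)|\le M\lambda$. At most $\eta N$ vertices violate
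the upper bound, and they meet at most $\beta N\lambda$ edges. The vertices
that violate the lower bound meet at most $q\beta N\lambda$ edges.

For typical $v$ and $i\in D(v)$, call the pair $(v,i)$ \emph{good} if
$|D(v)\cap B|\ge j_0$ and $F_{B\cup\{i\}}(v)$ is a full subcube, and
\emph{bad} otherwise. The variable $|D(v)\cap B|$ is binomial with mean at
least $\beta j$. By Chebyshev's inequality it is less than $j_0$ with
probability at most $4/(\beta j)\le\beta$. Next, $B\cup\{i\}$ is
distributed as $B$ conditioned on $i\in B$. Therefore
\begin{align*}
 \sum_{i\in D(v)}\Pr\big(F_{B\cup\{i\}}(v)\text{ is not a full subcube}\big)
 &=m\,\E\big[|D(v)\cap B|\,\mathbf 1_{F_B(v)\text{ is not a full subcube}}\big]\\
 &\le m\Big(\frac{|D(v)|}m+1\Big)\sqrt{\theta_v}
 \le(M+1)\lambda\sqrt{\theta_v},
\end{align*}
by the Cauchy--Schwarz inequality. Summing over $v$ and
using~\eqref{eq:theta}, we find that the expected number of bad pairs is at
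most $q\beta N\lambda+(M+1)\sqrt\theta N\lambda=(q+1)\beta N\lambda$. Fix a
set $B$ with at most this many bad pairs.

A \emph{tile} is a $B$-fiber that is a full subcube of dimension at least
$j_0$. Distinct tiles are disjoint. Two tiles are \emph{linked} if one is
obtained from the other by changing the value of a single coordinate
outside $B$, and all pairs of corresponding vertices are edges of $H$.

Consider an edge at $v$ in direction $i$, where $(v,i)$ is good. If
$i\in B$, the edge lies in a tile. If $i\notin B$, then
$F_{B\cup\{i\}}(v)$ splits into $q$ pairwise linked tiles of dimension
$|D(v)\cap B|$, and the edge joins two of them. A bad pair accounts for at
most $q-1$ edges. Hence all but at most $(q^2+q)\beta N\lambda$ edges of
$H$ lie in a tile or join two linked tiles.

\medskip\noindent\emph{Step 3: from trees of tiles to cycles.}
In the auxiliary graph whose vertices are the tiles and whose edges are the
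linked pairs, take an edge-maximal spanning forest of maximum degree at most
$b$. Partition $V(H)$ into \emph{classes}: the union of the tiles in each
tree is a class, and every vertex outside the tiles is a class by itself.

We claim that the class of a tree is the vertex set of a cycle. All tiles
of the tree project onto the same subcube of $[q]^B$. Fix a Hamilton cycle
$C$ of that subcube and place a copy of $C$ in every tile. Since $C$ has at
least $b$ edges, we can properly color the edges of the tree with edges of
$C$. For each tree edge, of color $xy$ say, delete the copies of $xy$ from
its two tiles. Then add the edge between the two copies of $x$ and the edge
between the two copies of $y$. The coloring is proper, so no edge is deleted
twice. Each operation merges two different cycles, and the claim follows.

Call a tile \emph{saturated} if its degree in the forest is $b$. In each
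tree all tiles have the same size, and at most a fraction $2/b\le\eta$ of
them are saturated. So the saturated tiles meet at most $\beta N\lambda$
edges of $H$. By maximality of the forest, two linked unsaturated tiles
belong to the same tree. Thus all but at most
$(q^2+q+1)\beta N\lambda\le2q^2\beta N\lambda$ edges of $H$ lie inside
classes. Applying Lemma~\ref{lem:iso} to each class $W$ gives
\[
 \sum_W|W|\log|W|\ge N\rho(H)-4q^2\beta N\lambda\ge(1-\eps^2)N\lambda.
\]
If $xN$ vertices lie in classes of size less than $N^{1-\eps}$, the left
side is at most $(1-x\eps)N\lambda$. Hence $x\le\eps$, and the remaining
classes provide the required cycles.
\end{proof}

\subsection{Depth first search finds a small dense subgraph}

The next lemma holds for arbitrary graphs. It is the version for cycles of
the DFS argument of~\cite{BKS}, and is essentially due to
Krivelevich~\cite{Kri}.

\begin{lem}\label{lem:dfs}
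Let $G$ be a connected graph with no cycle longer than $L\ge2$, and let
$1\le s<|G|$ be an integer. Then there is a proper subset $P$ of $V(G)$ with
$s\le|P|<2s$ that has at most $L$ neighbors outside $P$.
\end{lem}

\begin{proof}
Run DFS from any root. A vertex leaves the stack only when it has no
unvisited neighbor, so every edge joins a vertex to one of its ancestors in
the search tree. Let $v$ be a deepest vertex with at least $s$ proper
descendants. The subtree of each child of $v$ has at most $s$ vertices, so
some union $P$ of these subtrees has $s\le|P|<2s$. Every outside neighbor
$u$ of $P$ lies on the tree path from the root to $v$. If $u$ is at distance
$i\ge1$ from $v$ on this path, an edge from $P$ to $u$ closes a cycle of
length at least $i+2$. There are therefore at most $L$ choices for $u$.
\end{proof}

\begin{dfn}
Let $k>0$ be real and put $K=q^{k/2}$. A graph $H$ is a \emph{$k$-hub} if
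\begin{enumerate}
\item[(H1)] $\rho(H)\ge k-2/k$ and $|H|\le3k^2q^{k+1}$;
\item[(H2)] for every $1\le s\le K$, any two disjoint sets of at least $8s$
vertices each are joined in $H$ by more than $s$ disjoint paths.
\end{enumerate}
\end{dfn}

A path joining two sets is always taken to meet them only at its ends. Note
that (H1) and Lemma~\ref{lem:iso} give $|H|\ge q^{k-2/k}$.

\begin{lem}\label{lem:hub}
Let $k$ be a sufficiently large real number. If $\rho(G)\ge k$ and $G$ has
no cycle longer than $q^{k+1}$, then $G$ contains a $k$-hub.
\end{lem}

\begin{proof}
Put $L=q^{k+1}$ and $k'=k-1/k$. Let $G_0$ be a subgraph of $G$ of least
order with $\rho(G_0)\ge k$. It is connected, and each nonempty proper
subset $P$ of its vertices meets more than $(q-1)k|P|/2$ of its edges. If
$|G_0|\le\lceil k^2L\rceil$, put $G_1=G_0$. Otherwise apply
Lemma~\ref{lem:dfs} with $s=\lceil k^2L\rceil$, and let $G_1$ be the
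subgraph of $G_0$ induced by $P$ and its neighbors. Then
$\rho(G_1)\ge k|P|/(|P|+L)$. In both cases
\[
 |G_1|\le3k^2L,\qquad\rho(G_1)\ge k'.
\]

For $A\subseteq V(G_1)$ write $w(A)=2e(G_1[A])/(q-1)$. Choose a smallest
set $V\subseteq V(G_1)$ such that
\begin{equation}\label{eq:mader}
 |V|\ge8K\quad\text{and}\quad w(V)\ge k'(|V|-K).
\end{equation}
One exists, since $|G_1|\ge q^{k'}\ge8K$. Let $H=G_1[V]$. Then
$\rho(H)\ge7k'/8$, so $|V|\ge q^{7k'/8}$ and $K/|V|\le q^{-k/3}$. Using
\eqref{eq:mader} again, we get $\rho(H)\ge k'(1-q^{-k/3})\ge k-2/k$. This
proves (H1).

Suppose that (H2) fails for some $s$. By Menger's theorem, $V=A\cup B$,
where $|A\cap B|\le s$, both $A$ and $B$ are proper subsets of size at least
$8s$, and no edge joins $A\setminus B$ to $B\setminus A$. Say $|B|\ge|A|$.
Then $|B|\ge|V|/2\ge8K$, and minimality gives $w(B)<k'(|B|-K)$.

We claim that $w(A)\le k'(|A|-s)$. If $|A|\ge8K$, this again follows from
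minimality. If $|A|<8K$, then Lemma~\ref{lem:iso} gives
\[
 w(A)\le|A|\log(8K)\le\tfrac78k'|A|\le k'(|A|-s).
\]
Consequently $w(V)\le w(A)+w(B)<k'(|V|-K)$, contrary to~\eqref{eq:mader}.
\end{proof}

\subsection{Pasting the cycles together}

We now show that a hub is almost Hamiltonian. Moreover, almost all of it can
be added to any cycle that meets it in a moderate number of vertices.

\begin{lem}\label{lem:paste}
Let $\eps>0$, let $k$ be sufficiently large in terms of $\eps$, and put
$K=q^{k/2}$. Suppose that $G$ has no cycle longer than $q^{k+1}$ and that
$H\subseteq G$ is a $k$-hub.
\begin{enumerate}
\item[(a)] $H$ has a cycle of length at least $(1-\eps)|H|$.
\item[(b)] If $Z$ is a cycle of $G$ with
$K/2\le|V(Z)\cap V(H)|\le q^{3k/4}$, then $G$ has a cycle of length at least
$|Z|+(1-\eps)|H|$.
\end{enumerate}
\end{lem}

\begin{proof}
Asymptotic notation refers to $k\to\infty$. Let $H_0=H$ in (a), and
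$H_0=H-V(Z)$ in (b). By (H1) and Lemma~\ref{lem:small}, we have
$|H_0|=(1-o(1))|H|$, and both $\rho(H_0)$ and $\log|H_0|$ are $(1+o(1))k$.
Apply Lemma~\ref{lem:cover} to $H_0$ with parameter $\min\{\eps/2,1/25\}$.
We obtain at most $q^{k/20}$ disjoint cycles, each of length at least
$q^{9k/10}$, that cover at least $(1-\eps/2)|H_0|$ vertices. In (a), let $Z$
be one of these cycles.

We absorb the other cycles into $Z$ one at a time. Throughout, $Z$ is
disjoint from the cycles that remain and has at least $K/2$ vertices in $H$.
By (H2), more than $K/16$ disjoint paths in $H$ join $V(Z)\cap V(H)$ to the
union of the remaining cycles. Their interiors avoid $Z$ and all those
cycles. Put $r=\lceil q^{k/5}\rceil$. Since $Kq^{-k/20}/16>r^2$, more than
$r^2$ of the paths end on the same cycle $C$.

Divide each of $Z$ and $C$ into at most $r$ arcs with at most
$\lceil q^{k+1}/r\rceil$ vertices each. Some two of the paths start in the
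same arc of $Z$ and end in the same arc of $C$. In each of these two arcs,
remove the segment between the ends of the two paths, and then add the
paths. The result is a cycle that contains all but at most $2q^{4k/5+1}$
vertices of $Z\cup C$. It avoids the other remaining cycles, and it keeps
more than $K/2$ vertices of $C$. We take it as the new $Z$.

The total loss is at most $2q^{17k/20+1}=o(|H|)$ vertices, which gives both
bounds. In (a), every edge used belongs to $H$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:asym}}\label{sec:proof}

We begin with the approximate result, since the exact one uses it.

\paragraph{Proof of Theorem~\ref{thm:asym}.}
Let $G$ have average degree at least $d$, and put $k=d/(q-1)$. A cycle
longer than $q^{k+1}\ge m_q(d)$ would suffice, so assume that there is none.
By Lemma~\ref{lem:hub}, $G$ contains a $k$-hub $H$. Its average degree is at
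least $d-2(q-1)/k\ge d-\eps$, so $|H|\ge m_q(d-\eps)$. Now apply
Lemma~\ref{lem:paste}(a).\qed

\paragraph{Proof of Theorem~\ref{thm:main}.}
Fix a small constant $\xi=\xi(q)>0$, let $d$ be large in terms of $q$ and
$\xi$, and put $k=d/(q-1)$. The constants in $O(\xi)$ depend only on $q$. We
may assume that $G$ has no cycle of length at least $(1+\xi)q^k$.

Passing to a subgraph of least order with more than $d(|G|-1)/2$ edges, we
may also assume that
\begin{equation}\label{eq:min}
 e(G[A])\le d(|A|-1)/2\quad\text{for every nonempty proper }A\subset V(G).
\end{equation}
As $|G|\ge2$, we have $\rho(G)>k(1-1/|G|)\ge k/2$. Hence $|G|\ge q^{k/2}$,
and so $\rho(G)\ge k-\xi$. Moreover, $G$ is $2$-connected. Indeed, otherwise
two proper subsets with at most one common vertex would cover all vertices
and span all edges, and~\eqref{eq:min} would give $e(G)\le d(|G|-1)/2$.

\medskip\noindent\emph{Locating a subcube.}
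By Lemma~\ref{lem:hub}, $G$ contains a $(k-\xi)$-hub $H$. Then
$\rho(H)\ge k-2\xi$ and $|H|\ge q^{k-2\xi}$. By Lemma~\ref{lem:paste}(a),
$(1-\xi)|H|\le(1+\xi)q^k$. Thus $|H|=(1+O(\xi))q^k$ and $\df(H)=O(\xi)$.
Lemma~\ref{lem:iso} now gives a subcube $Q$ with
$|V(H)\triangle Q|=O(\xi)q^k$. Its dimension is $k+O(\xi)$. Both this
dimension and $k$ are integer multiples of $1/(q-1)$, so for small $\xi$
they are equal. In particular, $k$ is an integer.

We shall use twice that a vertex outside $Q$ has at most one neighbor in
$Q$. Let $Y=V(H)\setminus Q$, so that $|Y|\le q^{k-3}$ for small $\xi$. By
Lemma~\ref{lem:iso}, the number of edges of $H$ that meet $Y$ is at most
\[
 |Y|+\frac{q-1}2(k-3)|Y|\le\frac{q-1}2\rho(H)|Y|.
\]
Hence $\rho(H-Y)\ge\rho(H)\ge\kappa$, where $\kappa=k-2\xi$. By
Lemma~\ref{lem:hub}, $H-Y$ contains a $\kappa$-hub $H^*$. Thus
\[
 V(H^*)\subseteq Q,\qquad(1-O(\xi))q^k\le|H^*|\le q^k.
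\]

\medskip\noindent\emph{The whole graph lies in $Q$.}
Suppose that $X=V(G)\setminus Q$ is nonempty. By~\eqref{eq:min} applied to
$V(G)\cap Q$, more than $d|X|/2$ edges of $G$ meet $X$. At most $|X|$ of
them leave $X$, so $\rho(G[X])\ge k-2$. By Theorem~\ref{thm:asym}, $G[X]$
has a cycle $C'$ of length at least $q^{k-2}/2$. By
Lemma~\ref{lem:paste}(a), $H^*$ has a cycle $C$ of length at least
$|H^*|/2$.

As $G$ is $2$-connected, two disjoint paths join $C'$ to $C$. Together with
the longer arc of each cycle they form a cycle $R\cup P$. Here $R$ is a
subpath of $C'$ with at least $q^{k-2}/4$ vertices, and $P$ is a path with
the same ends that contains at least half of the vertices of $C$.

We now shorten $P$ so that Lemma~\ref{lem:paste}(b) applies. Put
$K=q^{\kappa/2}$. Let $U$ and $W$ consist of the first and the last
$\lceil8K\rceil$ vertices of $H^*$ along $P$, respectively. These sets are
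disjoint, so by (H2) they are joined in $H^*$ by more than $K$ disjoint
paths. More than $K/2$ of these paths do not start at one of the first
$\lfloor K/2\rfloor$ vertices of $U$. One of the latter, say $P'$, has at
most $2|H^*|/K$ vertices.

Replace the part of $P$ between the ends of $P'$ by $P'$. The path $P'$
avoids $R$, because $R$ lies outside $Q$. It meets the retained parts of $P$
only at its ends, because all vertices of $H^*$ on those parts belong to
$U\cup W$. We therefore obtain a cycle $Z\supseteq R$ with
\[
 K/2\le|V(Z)\cap V(H^*)|\le2\lceil8K\rceil+2q^k/K\le q^{3\kappa/4}.
\]
By Lemma~\ref{lem:paste}(b), $G$ has a cycle of length at least
\[
 |R|+(1-\xi)|H^*|\ge\Big(1+\frac1{4q^2}-O(\xi)\Big)q^k>(1+\xi)q^k,
\]
provided that $\xi$ is small enough. This contradiction shows that
$V(G)\subseteq Q$.

\medskip\noindent\emph{A Hamilton cycle of $Q$.}
The full subcube on $Q$ is $d$-regular, and
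\begin{equation}\label{eq:missing}
 \sum_{v\in V(G)}(d-\deg_Gv)=d|G|-2e(G)<d.
\end{equation}
Suppose that $V(G)\ne Q$, and let $x\in[1,q^k/2]$ be the smaller of $|G|$
and $q^k-|G|$. By Lemma~\ref{lem:iso}, the full subcube has at least
$(q-1)x(k-\log x)$ edges between $V(G)$ and $Q\setminus V(G)$. This
expression is concave in $x$ and is at least $d$ at both ends of the
interval, which contradicts~\eqref{eq:missing}.

So $V(G)=Q$, and by~\eqref{eq:missing} fewer than $d/2$ edges of the full
subcube are missing from $G$. Apply a uniformly random automorphism of the
full subcube to one of its Hamilton cycles. By edge-transitivity, the image
contains any given edge with probability $2/d$. The expected number of
missing edges on it is less than $1$. Hence $G$ contains a cycle of length
$q^k$.\qed

\paragraph{Proof of Corollary~\ref{cor:path}.}
Theorem~\ref{thm:main} gives a cycle, and hence a path, with at least $q^k$
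vertices. Suppose that no path has more than $q^k$ vertices, and let $J$ be a
component of average degree at least $d$. Then $J$ has a cycle of length
exactly $q^k$. This cycle spans $J$, since otherwise it could be opened and
extended to a longer path. So $\df(J)=0$ by Lemma~\ref{lem:iso}, and $J$ is a
full subcube of dimension $k$. In particular, no component has average degree
greater than $d$. Every component therefore has average degree exactly $d$,
and is such a subcube.\qed

\section{Sharpness}\label{sec:sharp}

\paragraph{Proof of Proposition~\ref{prop:sharp}.}
The graph $K_q^k$ has $q^k$ vertices and $dq^k/2$ edges, which proves the
first statement. For the second, let $J$ be obtained from $K_q^k$ by deleting
one vertex other than $(1,\dots,1)$. Then
\[
 |J|=q^k-1,\qquad e(J)=dq^k/2-d=d(|J|-1)/2.
\]
For any $t\ge1$, split the coordinates of $K_q^{kt}$ into $t$ blocks of size
$k$. Place a copy of $J$ on each block, with all other coordinates equal to
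$1$. Any two copies share only the vertex $(1,\dots,1)$. Their union $G$ thus
has $1+t(|J|-1)$ vertices and exactly $d(|G|-1)/2$ edges. Every cycle of $G$
lies in a single copy, and so has length less than $q^k$.\qed

\section{Concluding remarks}

We have determined, for large $d$, the exact number of edges per vertex that
forces a cycle of length at least $2^d$ in a subgraph of a hypercube. Every
finite path embeds in a hypercube, and hence so does every finite subgraph of
the grid $\mathbb Z^n$. The case $q=2$ of our results therefore applies to
grids as well.

Our proof needs $d\ge d_0(q)$, and we have not tried to optimize this
constant. Long's conjectures for the remaining values of $d$ are not settled
here, and it would be good to have an argument that works for every integer
$d\ge2$.

When $q-1$ does not divide $d$, write $d=(q-1)k+r$ with $0<r<q-1$. The
Cartesian product of $K_q^k$ and $K_{r+1}$ is $d$-regular and has $(r+1)q^k$
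vertices. It is natural to ask whether average degree $d$ always forces a
cycle of at least this length. Theorem~\ref{thm:asym} gives an approximate
answer in terms of $m_q$, and an exact one would seem to require a version of
Lemma~\ref{lem:iso} for these products.

\end{document}
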